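# A quasisymmetric Bing–Moise theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complete doubling metric space is quasisymmetrically equivalent to a geodesic space if and only if it has bounded turning. The geodesic metric can be chosen with an arbitrarily small increase in dimension. We also determine when it can be made Ahlfors regular, and show that the results are sharp.

## 1. Introduction

A metric space has *bounded turning* if any two points x, y lie in a continuum of diameter at most Cd(x,y). It is *doubling* if its Assouad dimension dim_A is finite. Two metrics d, D on X are *quasisymmetrically equivalent* if D(x,y)/D(x,z) ≤ η(d(x,y)/d(x,z)) for some homeomorphism η of [0,∞). A space is *Ahlfors Q-regular* if some measure gives every ball of radius r ≤ diam X a mass comparable to r^Q.

Bing [Bi] and Moise [Mo] proved that every Peano continuum is homeomorphic to a geodesic space. We consider the quantitative problem: **which spaces are quasisymmetrically equivalent to geodesic spaces?** Bounded turning is necessary, since quasisymmetries preserve it.

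### Previous results

For doubling spaces, bounded turning was known to be sufficient in two classes:

- arcs and circles, by Tukia and Väisälä [TV];
- trees, by Bonk and Meyer [BM], who also made the Hausdorff dimension of the geodesic tree arbitrarily close to 1. See [IV] for recent work on planar trees.

Meyer [Me] removed the doubling assumption for arcs and circles, using weak quasisymmetries. Under additional analytic hypotheses a space may already be quasiconvex; this holds for Ahlfors regular Loewner spaces [HK]. For a general complete doubling space of bounded turning, the best result I know is that of Tukia [Tu] and Mackay [Ma]: any two points are joined by a quasiarc. Such an arc can be made geodesic on its own, but this gives no metric on the whole space.

### New results

**Theorem 1.** *A complete doubling metric space (X,d) is quasisymmetrically equivalent to a geodesic space if and only if it has bounded turning. In that case, for all 0<α<1 and β>dim_A X, there are a geodesic metric D on X and a constant C such that*

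$$C^{-1}t^{\beta}\le \frac{D(x,y)}{D(x,z)}\le Ct^{\alpha}\qquad\text{whenever } 0<t=\frac{d(x,y)}{d(x,z)}\le 1. \tag{1}$$

The upper bound in (1) multiplies the Hausdorff and Assouad dimensions of any subset by at most 1/α. The conformal Hausdorff dimension and the conformal Assouad dimension Cdim_A are the infima of these dimensions over quasisymmetrically equivalent metrics. So, for the spaces of Theorem 1, **both conformal dimensions can be computed using only geodesic metrics.**

Following Azzam [Az], a continuum X is *antenna-like* if there is c>0 with the following property. Every ball of radius r<(diam X)/2 contains a simple triod, each tip of which has distance at least cr from the arc of the triod joining the other two tips. This property is quasisymmetrically invariant [Az].

**Theorem 2.** *Let X be a compact doubling space of bounded turning with more than one point, and let Q>Cdim_A X. Then X is quasisymmetrically equivalent to an Ahlfors Q-regular geodesic space if and only if X is antenna-like.*

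**Corollary 3.** *The visual boundary of every one-ended hyperbolic group is quasisymmetrically equivalent to a geodesic space. Unless the boundary is a circle, this space can be chosen Ahlfors Q-regular for any Q>Cdim_A.*

A homeomorphism f is a *weak quasisymmetry* if, for some H₀, the inequality |x−y| ≤ |x−z| implies |fx−fy| ≤ H₀|fx−fz|.

**Theorem 4.**

*(a) There is a compact tree of bounded turning that is not a weakly quasisymmetric image of any geodesic space.*

*(b) Theorem 1 fails for α=1. Theorem 2 fails for Q=Cdim_A X, even if X is itself Ahlfors Q-regular.*

Part (a) shows that the natural common generalization of [Me] and [BM] is false.

### Method

The starting point is the key idea of [Me]. Subdivide an arc into pieces of comparable diameter, and distribute a prescribed length among them in *geometric progressions*. Neighbouring pieces then have comparable lengths however many pieces there are, and the constants do not deteriorate from one generation to the next.

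We use such progressions along a dense network of quasiarcs, where they preserve lengths exactly. We use steeper progressions transversally to the network, where they prevent shortcuts. Building metrics from multiplicative weights is a familiar technique; see [CP, BM]. Straightening arcs at a variable scale, as in Lemma 5, is in the spirit of [MS].

### Conventions

Balls are closed. An *L-quasiarc* is an arc γ with diam γ[x,y] ≤ Ld(x,y) for all x,y∈γ. An arc joining a point to itself is that point.

In Sections 2–5, X is complete, doubling, of bounded turning, and has more than one point. It is therefore proper, and the continua in the definition of bounded turning can be taken to be arcs [Ma]. Fix α and β, and choose s with dim_A X<s<β; note that s>1. Choose C₀≥1 such that:

- any x, y are joined by an arc of diameter at most C₀d(x,y);
- for T≥1, an r-separated subset of a ball of radius Tr has at most C₀T^s points.

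Until Section 5, the constants in ≲ and ≍ depend only on C₀, s, α and β.

We use the following result.

**Straightening theorem** ([Ma], extending [Tu]). *Let Y be complete, doubling and of bounded turning. There are c,C>0, depending only on the constants of Y, with the following property. For every arc σ⊂Y and ε>0 there are an arc J with the same endpoints and a map π:J→σ such that, for x,y∈J,*

- *J[x,y] lies in the ε-neighbourhood of σ[πx,πy];*
- *diam J[x,y] ≤ Cd(x,y) if d(x,y) ≤ cε.*

*In particular, any two points of Y are joined by a C-quasiarc.*

## 2. Networks of quasiarcs

**Lemma 5.** *There is L≥1 with the following property. Let A,A′⊂X be closed, a∈A, a′∈A′, and 0<R=d(a,a′) ≤ 2 dist(A,A′). Then there is an L-quasiarc γ⊂B(a,LR), from some p∈A to some p′∈A′, such that*

$$d(z,p)\le L\operatorname{dist}(z,A),\qquad d(z,p')\le L\operatorname{dist}(z,A')\qquad(z\in\gamma). \tag{2}$$

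*Proof.* **Step 1: a transversal arc.** Put h=R/(8C₀). Join a to a′ by an arc of diameter at most C₀R. It contains a subarc that stays at distance at least h from A∪A′, starts at a point x₀ at distance h from A, and ends at distance h from A′.

Given x_i at distance 2^{-i}h from A, take an arc of diameter at most C₀2^{-i}h from x_i to A. Stop at its first point x_{i+1} at distance 2^{-i-1}h from A. These pieces form a path of diameter at most R/4 converging to some p∈A. This path stays at distance at least R/4 from A′.

Do the same at the other end, and erase loops while preserving the order. We obtain an arc σ from p to p′, within distance ≲R of a, such that

$$\operatorname{diam}\sigma[p,z]\lesssim \operatorname{dist}(z,A),\qquad \operatorname{diam}\sigma[z,p']\lesssim \operatorname{dist}(z,A')\qquad(z\in\sigma). \tag{3}$$

**Step 2: logarithmic coordinates.** By Assouad's theorem [He, Ch. 12], (X,d^{1/2}) embeds bi-Lipschitzly in some ℝ^N, quantitatively. Such an embedding changes only the constants in bounded turning, in (3), and in the desired conclusion. So assume that X is a closed subset of ℝ^N.

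For x≠p,p′ put g(x)=min(|x−p|,|x−p′|) and

$$\Phi(x)=\Big(\tfrac{x-p}{|x-p|},\ \log|x-p|,\ \tfrac{x-p'}{|x-p'|},\ \log|x-p'|\Big)\in\mathbb R^{2N+2}.$$

The identity

$$\frac{|x-y|^2}{|x||y|}=\Big|\frac x{|x|}-\frac y{|y|}\Big|^2+4\sinh^2\Big(\tfrac12\log\frac{|x|}{|y|}\Big)$$

shows that

$$|\Phi x-\Phi y|\asymp |x-y|/g(x)\quad\text{if either side is below a small absolute constant.} \tag{4}$$

The set X′=Φ(X∖{p,p′}) is closed. By (4), there is c₁∈(0,1/4) such that points of X′ at distance t≤c₁ are joined in X′ by an arc of diameter ≲t. Let Z be a maximal c₁-separated subset of X′, and set

$$Y=(X'\times\{0\})\cup(Z\times[0,1])\cup(\mathbb R^{2N+2}\times\{1\})\subset\mathbb R^{2N+3}.$$

This space is complete and doubling. It also has bounded turning, with a controlled constant. Indeed, each point is joined to the top hyperplane by a path of bounded diameter, which handles pairs at distance at least c₁. A closer pair either lies on one vertical segment, or can be moved vertically, by at most its distance, into the bottom or the top layer.

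**Step 3: straightening.** Exhaust σ∖{p,p′} by compact subarcs σ_m. Apply the straightening theorem in Y to Φ(σ_m)×{0}, with a small fixed ε<1. The resulting arc misses the top layer, so it cannot enter a vertical segment. It therefore pulls back to an arc J_m⊂X.

By (4), there is a map π:J_m→σ such that each z∈J_m[x,y] has a point z*∈σ[πx,πy] with |z−z*| ≲ εg(z*). For small ε, (3) gives

$$|z-p|\asymp|z^*-p|\lesssim \operatorname{dist}(z^*,A)\lesssim\operatorname{dist}(z,A),$$

and similarly for p′. Thus J_m satisfies (2) and the required size bound, uniformly in m.

The J_m are also uniform quasiarcs. If |x−y|/g(x) is below a small constant, this follows from the straightening theorem and (4). Otherwise we may assume that |x−p| ≲ |x−y|. Then x, y, πx and πy all lie within distance ≲|x−y| of p. By (3), so does σ[πx,πy], and hence so does J_m[x,y].

A subsequential Hausdorff limit of the J_m is thus a compact doubling set of uniformly bounded turning. It contains p and p′, and satisfies (2) and the size bound. Take γ to be a quasiarc from p to p′ in this set. ∎

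Fix L from Lemma 5 and a point o∈X. For a well-ordered family of arcs, let F_γ be the union of {o} and all arcs preceding γ. A **t-network** is a well-ordered, possibly empty, family of L-quasiarcs of diameter at least t such that:

> **(T)** For each arc γ of the family and each z∈γ, some endpoint p of γ lies in F_γ and satisfies d(z,p) ≤ L dist(z,F_γ).

In particular, γ meets F_γ only in endpoints of γ. The *support* of the network is the union of {o} and all its arcs.

**Lemma 6.** *There are constants M, L₀≥1 and b∈(0,1/20) such that every t-network, with support F, has the following properties.*

*(a) At most M of its arcs meet any ball of radius t. In particular, F and all F_γ are closed.*

*(b) If x,y∈F and d(x,y) ≤ t/L₀, then x and y are joined by an arc in F of diameter at most L₀d(x,y).*

*(c) Every arc ω⊂F of diameter at least t contains a point z, at distance more than 10Lbt from the endpoints of ω, such that B(z,10bt) meets only one arc of the network.*

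*Proof.* (a) An arc γ of the network that meets B(x,t) contains three t/4-separated points in B(x,2t). One of them, z_γ, has distance at least t/8 from both endpoints of γ. By (T), the points z_γ are t/(8L)-separated. Their number is therefore bounded.

(b) Let the *rank* of a point be the first arc containing it, except that o has a rank below all arcs. Points of equal rank can be joined along their common quasiarc.

If x has rank γ and y has lower rank, replace x by the endpoint given by (T), moving along γ. This strictly lowers the larger rank of the pair, and multiplies its distance by at most L+1. Repeat this step. The k-th replacement uses an arc, different from the earlier ones, within distance (L+1)^{k−1}d(x,y) of the original point x. If (L+1)^M d(x,y) ≤ t, then (a) allows at most M replacements. This proves (b).

(c) Fix x∈ω. Let P consist of the endpoints of ω and of all network arcs meeting B(x,t), so that #P ≤ 2M+2. The function d(x,·) takes all values in [0,t/2] on ω. Hence some z∈ω∩B(x,t/2) has dist(z,P) ≥ t/(8M+8).

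If two network arcs meet B(z,10bt), then by (T) the later one has an endpoint within 30Lbt of z. For small b this is impossible. ∎

**Proposition 7.** *There is c₀∈(0,1) such that every r-network can be extended, by appending arcs, to a c₀r-network whose support Γ has the following properties. It is 2r-dense in X, and any x,y∈Γ are joined by an arc in Γ of diameter ≲d(x,y).*

*Proof.* **Density.** Run through a maximal r-separated subset of X. Whenever its current point v has distance at least r from the current support F, append the arc given by Lemma 5 for A=F and A′={v}. We obtain an r-network whose support F⁰ is 2r-dense.

**Connections.** Let V be a maximal r/L₀-separated subset of F⁰. It is 3r-dense in X. For each ordered pair (u,v) of distinct points of V with d(u,v) ≤ 7r, we will connect u to v inside U=B(u,43Lr).

Colour these pairs with a bounded number of colours, so that distinct pairs of one colour have first points more than 200Lr apart. We treat the colours in succession, each in several rounds.

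Suppose that at the start of a round we have a t-network with support F, where t≤r. Consider a pair (u,v) of the current colour that is not yet connected by a path in F∩U. Put U′=B(u,42Lr). Let A be the set of points of F∩U′ connected to u by a path in F∩U, and let A′=(F∩U′)∖A.

By Lemma 6(b), points of U′ in different path components of F∩U are more than t/L₀ apart. Thus A and A′ are closed, dist(A,A′) ≥ t/L₀, and only ≲(r/t)^s path components of F∩U meet U′.

Start with (a,a′)=(u,v), and write R=d(a,a′) and W=B(a,2LR). If some pair in (A∩W)×(A′∩W) has distance less than R/2, replace (a,a′) by that pair and repeat. This process terminates. The point a moves by at most 28Lr in total, so W⊂U′ throughout.

Now Lemma 5 applies to A∩W and A′∩W. It gives an arc γ⊂B(a,LR) of diameter at least t/L₀. For z∈γ, all points of F nearest to z lie in W. Hence γ satisfies (T) relative to F.

Append these arcs, one for each unconnected pair of the current colour, in any order. Arcs belonging to different pairs are more than 100Lr apart. They therefore do not affect (T) for each other, and do not enter each other's balls U. The result is a t/L₀-network. For each pair treated, the number of path components of F∩U meeting U′ has dropped.

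So one colour requires ≲(r/t)^s rounds, where t is the value at the start of that colour. By induction over the colours, the total number of rounds is bounded. We end with a c₀r-network.

**Bounded turning.** If d(x,y) ≤ c₀r/L₀, use Lemma 6(b). Otherwise, first join x and y to points of V by paths in Γ of diameter ≲r. For points of F⁰ this is possible by Lemma 6(b), and for points on later arcs it is possible by construction.

Join these two points of V by an arc in X of diameter ≲d(x,y). Along this arc there is a chain of points of V, each within 3r of the arc, with steps at most 7r. Concatenate the connections built above. ∎

## 3. Edges and their lengths

We use two large parameters. The first, K≥1, is fixed in Lemma 9. The second, λ, is then taken sufficiently large in terms of K. **The implicit constants in Sections 3 and 4 depend on neither K nor λ.**

### Edges

Put r_n=λ^{-n} for n≥0, and H=1/b. Assume λ≥1/c₀. Starting with the empty network, apply Proposition 7 successively with r=Hr_n/c₀. This gives increasing Hr_n-networks 𝒩_n with supports Γ_n.

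An arc of diameter at least t can be cut into finitely many subarcs with diameters in [t,2t]: remove initial subarcs of diameter t while the remainder has diameter greater than 2t. In this way, cut the arcs of 𝒩_n into ***n*-edges** with diameters in [r_n,2r_n], refining the (n−1)-edges.

An n-edge contained in an (n−1)-edge is called *old*, and is a *child* of that edge. All other n-edges are *new*.

The following properties hold, with a constant C₁≥1.

- **(G1)** Γ_n is C₁r_n-dense. Any x,y∈Γ_n are joined by an arc in Γ_n of diameter at most C₁d(x,y).
- **(G2)** Each n-edge e has a point z_e such that B(z_e,10br_n) meets no other n-edge. Consequently, for T≥1, only ≲T^s of the n-edges meet a ball of radius Tr_n.
- **(G3)** Every arc in Γ_n of diameter at least Hr_n contains an n-edge.
- **(G4)** A nondegenerate arc ω⊂Γ_{n+1} that meets Γ_n exactly in its two endpoints has diameter at least Hr_{n+1}.

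Property (G1) is Proposition 7. For (G2), apply Lemma 6(c) to e with t=r_n. The quasiarc property excludes the other edges of the same network arc. For (G3), apply Lemma 6(c) with t=Hr_n. It gives a subarc of diameter at least 10r_n inside a single network arc, and such a subarc contains an edge.

For (G4), let γ be the largest rank of a point of ω, which exists by local finiteness. Then ω⊂F_γ∪γ, and both endpoints of ω lie in F_γ. The closure of a component of ω∖F_γ is a subarc of γ with both ends in F_γ. By (T), it is all of γ.

### Lengths

Put

$$C_2=26C_1H,\qquad \Lambda=C_2+s,\qquad \delta=\lambda^{-\beta}.$$

We construct functions w_n on X, with w₀=1 and w_{n+1}=w_nρ_n, and give each n-edge the length

$$\ell(e)=\begin{cases}w_n(z_e)&\text{if } e \text{ is old},\\ K\,w_n(z_e)&\text{if } e\text{ is new}.\end{cases}$$

The construction will ensure:

- **(W1)** δ ≤ ρ_n ≤ λ^{-α}, and log ρ_n is (Λ+1)/r_{n+1}-Lipschitz.
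- **(W2)** The length of each edge is the sum of the lengths of its children.

For λ≥2, property (W1) at the earlier levels makes log w_n Lipschitz with constant 2(Λ+1)/r_n. Hence

$$w_n(x)\asymp w_n(y)\qquad\text{if }d(x,y)\lesssim r_n. \tag{5}$$

Suppose that w_n is given, and write r′=r_{n+1}. On each n-edge e, choose one point at distance ir′ from z_e for each integer 0≤i≤bλ. Call this set P_e. It has at least bλ points, and for T≥1 a ball of radius Tr′ contains at most 3T of them.

For parameters θ_e∈[0,1], define

$$h(x)=\max\Big\{\delta,\ \sup_e\,\theta_e\exp\big(-\operatorname{dist}(x,P_e)/r'\big)\Big\},$$

$$\rho_n(x)=\min\Big\{\lambda^{-\alpha},\ h(x)\exp\big(\Lambda\operatorname{dist}(x,\Gamma_n)/r'\big)\Big\}. \tag{6}$$

These are the two geometric progressions described in the introduction.

The term belonging to e can exceed δ only within distance βr′ log λ of P_e. For large λ, this region lies in B(z_e,2br_n). By (G2), the restriction of h to e depends only on θ_e. Consider the continuous function

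$$S_e(\theta_e)=\sum_{f\text{ child of }e}w_n(z_f)h(z_f).$$

By (G2) and (5), S_e(0) ≲ λ^{s−β}w_n(z_e). So S_e(0)<ℓ(e) for large λ. At least bλ/3 children f meet P_e, and each of them has h(z_f) ≥ θ_e exp(−2). Hence S_e(θ_e) ≳ θ_eλw_n(z_e).

By the intermediate value theorem, we can choose

$$\theta_e\lesssim K/\lambda\qquad\text{with}\qquad S_e(\theta_e)=\ell(e). \tag{7}$$

For large λ we get h ≤ λ^{-α}. Thus ρ_n=h on Γ_n, and (W2) follows. Since log h is 1/r′-Lipschitz, (W1) holds as well.

The diameters and lengths of the n-edges tend uniformly to zero. By (W2), the lengths therefore define a nonatomic measure on each network arc. Let μ be the sum of these measures. Distinct network arcs share at most two points, so μ(e)=ℓ(e) for every edge e.

## 4. New arcs create no shortcuts

Fix n, keep the notation r′ and h, and put

$$T(x)=1+\operatorname{dist}(x,\Gamma_n)/r'.$$

By (G1), T(x) ≲ λ.

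**Lemma 8.** *Let x∈X and T=T(x). Any two points of Γ_n∩B(x,8HTr′) are joined by an arc in Γ_n of μ-measure ≲ T w_{n+1}(x).*

*Proof.* Take the arc given by (G1). It is covered by old (n+1)-edges f with z_f∈B(x,C₂Tr′). Let Σ be the sum of h(z_f) over all such edges. By (5), the arc has measure ≲w_n(x)Σ. It suffices to show that Σ ≲ Tρ_n(x). We compare Σ with each term in (6).

First, there are ≲T^s edges in the sum, and log h is 1/r′-Lipschitz. Therefore

$$\Sigma\lesssim T^s\exp(C_2T)\,h(x)\le\exp(\Lambda T)\,h(x)\lesssim h(x)\exp\big(\Lambda\operatorname{dist}(x,\Gamma_n)/r'\big).$$

Second, the terms equal to δ contribute

$$\lesssim T^s\delta\lesssim T\lambda^{s-1-\beta}\le T/\lambda.$$

For every other term, z_f lies within βr′ log λ of a point of some P_e. That point belongs to B(x,(C₂T+β log λ)r′). This ball has radius ≲r_n, so it meets boundedly many n-edges. It therefore contains ≲T log λ points of the sets P_e. Each of these points accounts for ≲(log λ)^s edges f. By (7),

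$$\Sigma\lesssim TK\lambda^{-1}(\log\lambda)^{s+1}.$$

Since α<1, this gives Σ ≤ Tλ^{-α} once λ is large in terms of K. ∎

**Lemma 9.** *For a suitable K and a constant C₃, the following holds. For every arc ω⊂Γ_{n+1} from x to y, there is an arc ω′⊂Γ_n from some x′ to some y′ with*

$$\mu(\omega')\le\mu(\omega),\qquad d(x,x')\le C_3r_n,\qquad d(y,y')\le C_3r_n.$$

*Proof.* Suppose first that the interior of ω misses Γ_n. In this case we also arrange that any endpoint lying in Γ_n is not moved.

If diam ω<Hr′, then by (G4) at most one endpoint lies in Γ_n. Let ω′ be that endpoint if there is one, and otherwise a point of Γ_n nearest to x.

If diam ω≥Hr′, cut ω at points x=x₀,…,x_m=y into subarcs with diameters in [Hr′,2Hr′]. By (G3), each contains an (n+1)-edge, which must be new. By (5),

$$\mu(\omega)\gtrsim K\sum_{j<m}w_{n+1}(x_j). \tag{8}$$

Let p_j∈Γ_n be nearest to x_j, and put T_j=T(x_j). Then |T_{j+1}−T_j| ≤ 2H.

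For an index i, let k=k(i)=⌈T_i/(4H)⌉, and suppose that i+k≤m. For i≤j<i+k we have T_i/2 ≤ T_j ≤ 3T_i/2 ≤ 6Hk. For such j and for l∈{i,i+k},

$$d(x_j,p_l)\le 2d(x_j,x_l)+T_jr'\le(4Hk+T_j)r'\le 8HT_jr'.$$

Apply Lemma 8 at the point x_j, i≤j<i+k, where w_{n+1} is smallest. It joins p_i to p_{i+k} by an arc in Γ_n of measure

$$\lesssim k\min_{i\le j<i+k}w_{n+1}(x_j)\le\sum_{i\le j<i+k}w_{n+1}(x_j). \tag{9}$$

Start at i=0, and repeat the step i↦i+k(i) for as long as i+k(i)≤m. By (8) and (9), the resulting path from p₀ to the final point p_i has measure at most (C/K)μ(ω). Here C is independent of K and λ. **Fix K≥max(C,1).** Let ω′ be an arc in this path with the same endpoints.

We have d(x,p₀) ≲ r_n. At the final index,

$$d(y,p_i)\le(2Hk(i)+T_i)r'\lesssim r_n.$$

If x∈Γ_n, then p₀=x. If y∈Γ_n and i<m, then T_i ≤ 1+2H(m−i) ≤ 4H(m−i), so k(i) ≤ m−i. In that case the process stops only at i=m, where p_m=y.

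For a general arc ω, the set ω∖Γ_n has finitely many components, by (G4) and uniform continuity. Replace the closure of each component as above. This gives a path in Γ_n of measure at most μ(ω), which contains the required arc. ∎

## 5. Proof of Theorem 1

Fix λ large enough for Sections 3 and 4, with λ ≥ 4C₃+H. From now on, constants may depend on K and λ.

On the dense set Γ=⋃Γ_n define

$$D(x,y)=\inf\{\mu(\omega):\ \omega\text{ is an arc from }x\text{ to }y\text{ in some }\Gamma_m\}.$$

This function is symmetric and satisfies the triangle inequality.

**Upper bound: if d(x,y) ≤ r_n, then D(x,y) ≲ w_n(x).** Let x_j and y_j be points of Γ_j nearest to x and y. For large j they equal x and y. By (G1), (G2) and (5),

$$D(x_j,x_{j+1})\lesssim w_j(x),\qquad D(y_j,y_{j+1})\lesssim w_j(y),\qquad D(x_n,y_n)\lesssim w_n(x).$$

Sum over j≥n, using w_{j+1} ≤ λ^{-α}w_j and w_n(y)≍w_n(x).

**Lower bound: if d(x,y) ≥ r_n, then D(x,y) ≳ w_n(x).** Let ω⊂Γ_m join x to y, where we may assume m≥n+1. Repeated use of Lemma 9 gives an arc in Γ_{n+1} of no greater measure, whose endpoints have moved by at most 2C₃r_{n+1} each. Its diameter is at least r_n−4C₃r_{n+1} ≥ Hr_{n+1}.

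By (G3), its initial subarc of diameter Hr_{n+1} contains an (n+1)-edge. Hence μ(ω) ≳ w_{n+1}(x) ≥ δw_n(x).

**The metric on X.** Since w_n ≤ λ^{-αn}, the function D extends continuously to X×X. The two bounds give

$$D(x,y)\asymp w_n(x)\qquad\text{if } r_{n+1}\le d(x,y)<r_n, \tag{10}$$

and D(x,y) ≳ 1 if d(x,y)≥1. As δ^n ≤ w_n ≤ λ^{-αn}, D is a metric uniformly equivalent to d. In particular, it is complete and locally compact.

Bisecting a nearly minimizing arc with respect to μ gives approximate D-midpoints for pairs in Γ. By density, all pairs in X have approximate midpoints. Thus (X,D) is a length space, and it is geodesic by the Hopf–Rinow theorem.

For m≥n, (W1) gives

$$\lambda^{-\beta(m-n)}\le w_m(x)/w_n(x)\le\lambda^{-\alpha(m-n)}.$$

With (10), this proves (1) whenever d(x,z)<1. If X is bounded, rescale it so that diam X<1, and the proof is complete.

**Unbounded spaces.** Apply the construction to d/j for j=1,2,…. This gives geodesic metrics D_j satisfying (1) for d(x,z)<j, with a constant independent of j. Normalize them by D_j(o,o′)=1 for a fixed o′≠o.

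By (1), on each bounded set the D_j are uniformly bounded and equicontinuous for large j. For fixed x≠y, the numbers D_j(x,y) also stay away from zero. So a subsequence converges locally uniformly to a metric D satisfying (1). This metric is complete, since quasisymmetries preserve completeness.

Fix T>1 with CT^{-α}<1. For large j, a D_j-geodesic from x to y cannot contain a point z with d(x,z)=Td(x,y), since (1) would then give D_j(x,y)<D_j(x,z). The D_j-midpoints of x and y therefore stay in a compact set, and subconverge to a D-midpoint. A complete space with midpoints is geodesic.

Finally, (1) implies quasisymmetric equivalence, with η(t)=C max(t^α,t^β). ∎

## 6. Ahlfors regular geodesic metrics

*Proof of Theorem 2.* Since X is a nondegenerate continuum, Q>1.

**Necessity.** By quasisymmetric invariance, we may assume that X is geodesic and Q-regular. Given B(x,t) with t<(diam X)/2, take a geodesic σ of length t/2 starting at x, with midpoint m.

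The εt-neighbourhood of σ has measure ≲ε^{Q−1}t^Q. For a small fixed ε, some point a∈B(m,t/16) lies outside this neighbourhood. A shortest geodesic from a to σ lies in B(m,t/8), while the endpoints of σ have distance t/4 from m. This geodesic and σ form the required triod.

**Sufficiency.** After a quasisymmetric change of metric, assume that dim_A X<s<Q and diam X=1/2. Choose s/Q<α<1 and β=s+1. In the next two steps, constants may depend on Q and the antenna constant c, but not on K or λ.

*Step 1: holes.* There is κ∈(0,1/2) such that, for any L-quasiarc γ, every ball B(x,t) with t<1/4 contains a ball of radius κt missing γ.

Otherwise, every point of B(x,t/2) is within κt of γ. Take a triod in B(x,t/2) as in the definition of antenna-like. Let a₁,a₂,a₃ be its tips, and choose a_i′∈γ within κt of a_i. Relabel so that a₂′∈γ[a₁′,a₃′].

Let E be the arc of the triod from a₁ to a₃. Following E gives a chain in γ from a₁′ to a₃′, within κt of E and with steps at most 3κt. The subarcs of γ between consecutive points cover γ[a₁′,a₃′]. Hence dist(a₂,E) ≤ (3L+2)κt. For small κ this contradicts dist(a₂,E) ≥ ct/2.

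Let Z_n be a maximal r_n-separated subset of X. By Lemma 6(a), at most M arcs of 𝒩_n meet B(v,r_n/5), for v∈Z_n. Avoiding these arcs and the point o in succession gives balls

$$B(a_v,3b'r_n)\subset B(v,r_n/5)\setminus\Gamma_n,$$

with a small constant b′>0. Assign to each point of Z_{n+1} a nearest point of Z_n as its parent.

*Step 2: adding mass in the holes.* Given w_n, construct ρ_n as in Section 3. This time put w_{n+1}=w_n ρ̃_n, where

$$\tilde\rho_n(x)=\max\Big\{\rho_n(x),\ \max_{v\in Z_n}\tau_v\exp\big(-\operatorname{dist}(x,B(a_v,b'r_n))/r_{n+1}\big)\Big\}$$

and τ_v∈[0,1]. For large λ, the term belonging to v exceeds δ only inside B(a_v,2b′r_n). It therefore affects neither Γ_n nor the children of other points of Z_n. We choose τ_v so that

$$\sum_{y\text{ child of }v}w_{n+1}(y)^Q=w_n(v)^Q. \tag{11}$$

For τ_v=0, the left side is ≲λ^{s−αQ}w_n(v)^Q, which is less than the right side for large λ. Since X is connected, B(a_v,b′r_n) contains ≳λ points of Z_{n+1}, all of them children of v. So the left side is ≳λτ_v^Q w_n(v)^Q. Thus (11) has a solution τ_v ≲ λ^{-1/Q}.

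For large λ, the function ρ̃_n satisfies (W1) with α replaced by 1/(2Q). It equals ρ_n on Γ_n, so (W2) holds. It is at least ρ_n everywhere, so Lemma 8 holds. The proofs of Lemma 9 and Section 5 now apply unchanged. They give a geodesic metric D that is quasisymmetrically equivalent to d and satisfies (10).

*Step 3: the measure.* The set Z₀ is a single point. By (11), there is a probability measure on infinite parent–child sequences that gives mass w_n(v)^Q to the sequences passing through v∈Z_n. Each such sequence converges to a point within 2r_n of v. Let ν be the image measure on X. By (5) and doubling,

$$\nu(B(x,3r_n))\asymp w_n(x)^Q.$$

Given 0<t≤diam_D X, choose n with w_n(x)≍t. By (10) and the geometric decay of the weights, there is a fixed k such that

$$B(x,3r_{n+k})\subset B_D(x,t)\subset B(x,3r_{\max(n-k,0)}).$$

Hence ν(B_D(x,t))≍t^Q. ∎

*Proof of Corollary 3.* The boundary X is doubling [Co] and has bounded turning [BK], so Theorem 1 applies. Suppose that X is not a circle. We check that it is antenna-like.

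The group acts minimally, so X is not an arc. A nondegenerate Peano continuum that is neither an arc nor a circle contains a simple triod. Pairs of fixed points of loxodromic elements are dense in X×X, so every nonempty open set contains a translate of a small triod. By compactness, for each ε>0 there are finitely many triods such that every ball of radius ε contains one of them.

Each rescaled open ball (B(x,t),d/t), with t≤diam X, is uniformly bi-Lipschitz to an open subset of X [BoK, §3]. An arc that starts at the image of x and leaves this subset must meet the image of the sphere of radius t/2. By bounded turning, the subset therefore contains a ball of a fixed radius ε. Pulling back one of the finitely many triods proves the claim. Now apply Theorem 2. ∎

## 7. Sharpness

*Proof of Theorem 4(a).* For positive integers n and N, give the spine [0,N] the metric min(|x−y|,1). At each i=0,…,N−1 attach a Euclidean segment of length n, with tip t_i. Distances between different pieces are measured through the attaching points.

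Rescale these countably many combs so that their diameters tend to zero, and glue them in the same way at their points 0. The result is a compact tree in which diam[x,y]=d(x,y) for all x, y.

Suppose that D is a geodesic metric on this tree, and that the identity from D to d is a weak quasisymmetry with constant H₀. Consider a comb with n>H₀, and undo its rescaling. Let S be the D-length of its spine. Since arcs in a tree are unique, every arc is a D-geodesic.

For every point z of the spine we have d(i,t_i)>H₀d(i,z), and therefore D(i,t_i)>D(i,z). It follows that D(i,t_i) ≥ S/2.

The arc from t_i to i+1 is isometric to an interval in both metrics. A weak quasisymmetry between intervals is quantitatively quasisymmetric, and so is its inverse [He, Ch. 10]. Hence

$$D(i,t_i)\le C(H_0,n)\,D(i,i+1).$$

Summing over i gives NS/2 ≤ C(H₀,n)S. This is false for large N. ∎

*Proof of Theorem 4(b).* Consider Rickman's rug: the square [0,1]² with

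$$d((x,y),(x',y'))=|x-x'|+|y-y'|^{1/2}.$$

It has bounded turning and is antenna-like. It is 3-regular with respect to Lebesgue measure m, and has conformal dimension 3 [He, Ch. 15].

Suppose that D is a quasisymmetrically equivalent geodesic metric that either satisfies (1) with α=1 or is 3-regular. We show that in both cases:

> (∗) There are an interior point z and C≥1 such that, for each ε>0 and all sufficiently small r, we have C⁻¹d(u,v) ≤ D(u,v) ≤ Cd(u,v) whenever u,v∈B(z,r) and d(u,v)≥εr.

*The case α=1.* Here D≲d. Consider the closed sets

$$E_k=\{u: D(u,v)\ge d(u,v)/k\text{ for all }v\}.$$

If u lies in none of them, (1) gives D(u,v)/d(u,v)→0 as v→u. If all E_k were null, Fubini's theorem would give a horizontal segment that is a D-Lipschitz curve with zero speed almost everywhere. This is impossible.

So some E_k has a density point z in the interior of the square. Every point of B(z,r) is within o(r) of E_k, and (∗) follows.

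*The 3-regular case.* Let ν be a 3-regular measure for D. Quasisymmetry gives

$$D(u,v)^3\asymp\nu(B(u,d(u,v))). \tag{12}$$

Suppose that ν is singular with respect to m. The functions f_r(u)=r⁻³ν(B(u,r)) are bounded in L¹(m) and tend to zero almost everywhere. By uniform integrability, ∫f_r^{1/3}dm→0. On the other hand, cutting horizontal segments into pieces of length r=1/j and using (12) gives

$$D((0,y),(1,y))\lesssim\int_0^1 f_r(x,y)^{1/3}\,dx.$$

The left side is bounded below, which is a contradiction.

The differentiation theorem therefore gives an interior point z and a number g>0 with |ν−gm|(B(z,3r))=o(r³). Together with (12), this proves (∗).

*The contradiction.* Put κ=1/(2C²), fix ε<κ²/2, and take r small. Let z′ lie vertically above z with d(z,z′)=κr. Then D(z,z′) ≤ r/(2C). By (∗), a D-geodesic from z to z′ stays in B(z,r).

Divide this geodesic into steps of d-distance εr, with a possibly shorter last step. Each full step has D-length at least εr/C, so there are at most 2/ε steps. Each step changes the second coordinate by at most ε²r². Hence κ²r² ≤ 2εr², a contradiction. ∎
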